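\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\KL}{KL}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
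\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\eps}{\varepsilon}

\title{Graph counting by girth and near-Behrend bounds for binary systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Filmus, Hatami, Hosseini, and Kelman (FOCS 2024) showed that a subset of a finite abelian group $G$ avoiding a binary system of linear forms has density at most $\exp(-\Omega(\log^{1/16}|G|))$. We replace the exponent $\frac1{16}$ by $\frac{g-2}{2g-2}-o(1)$ whenever the graph underlying the system has no cycle shorter than $g$, where $g=3$ or $g\ge4$ is even. The exponent does not depend on the number of forms. It is at least $\frac13-o(1)$ for every triangle-free system, and it tends to $\frac12$ with the girth. By Behrend's construction this limit is best possible. Over $\F_q^n$ we obtain the exponent $1-\frac2g-o(1)$.

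The main tool is a sparse \emph{graph counting lemma} in which the density increment grows with the girth of the counted graph $H$. Its exponent is optimal for every $H$ whose girth is three or even. The lemma needs no assumption on degrees, and for triangle-free $H$ it finds the increment on a rectangle of polynomial, rather than quasipolynomial, density. We pass from rectangles to Bohr sets by an entropic almost-periodicity argument.
\end{abstract}

\section{Introduction}

A \emph{graph counting lemma} explains an unexpected number of copies of a fixed graph $H$ in a large graph by exhibiting two vertex sets with an unexpected number of edges between them. For dense graphs such lemmas go back to Thomason~\cite{Tho} and to Chung, Graham, and Wilson~\cite{CGW}. Conlon, Fox, and Zhao~\cite{CFZ} treated subgraphs of sparse pseudorandom hosts.

Filmus, Hatami, Hosseini, and Kelman~\cite{FHHK}, building on work of Kelley and Meka~\cite{KM} and of Kelley, Lovett, and Meka~\cite{KLM}, found a sparse counting lemma that needs no host and produces an \emph{increase} in density. They used it to extend the Kelley--Meka bound for three-term progressions to all binary systems of linear forms.

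The parameters of their lemma have the same shape for every $H$. In this paper we show that the right parameters are governed by the girth of $H$, and that the resulting gain can be carried over to the arithmetic problem with almost no loss. Throughout, an integer $g$ is called \emph{admissible} if $g=3$, or if $g\ge4$ is even.

\subsection{A counting lemma sensitive to girth}

View a graph on a finite set $\cX$ as a symmetric function $A\colon\cX\times\cX\to\{0,1\}$. Let $\alpha=\Ex A>0$ be its density, and put $L=\log(e/\alpha)$. For a graph $H$ with $m$ edges, let $t_H(A)=\Ex\prod_{uv\in E(H)}A(\bx_u,\bx_v)$, where the $\bx_v\in\cX$ are uniform and independent.

\begin{theorem}[\cite{FHHK}]\label{thm:old}
For every $H$ and $\eps>0$ there is $\delta>0$ with the following property. If $|t_H(A)-\alpha^m|\ge\eps\alpha^m$, then either an $e^{-O(L)}$ fraction of the vertices have degree at most $(1-\delta)\alpha|\cX|$, or $\Ex_{S\times T}A\ge(1+\delta)\alpha$ for some $S,T\subseteq\cX$ of densities at least $e^{-O(L^2)}$. The implied constants depend on $H$ and $\eps$.
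\end{theorem}

We prove the following strengthening.

\begin{theorem}[Main graph counting lemma]\label{thm:graph}
Let $g$ be admissible, let $H$ have girth at least $g$, and let $\eps>0$. There is $\delta>0$ such that if $|t_H(A)-\alpha^m|\ge\eps\alpha^m$, then some $S,T\subseteq\cX$, of densities $s$ and $t$, satisfy
\[
\Ex_{S\times T}A\ \ge\ e^{\delta}s^{-\kappa}t^{-\delta}\,\alpha,\qquad\text{where }\kappa=\delta L^{-2/(g-2)}.
\]
Moreover, $s,t\ge e^{-L/\delta}$ if $g\ge4$, while $s\ge e^{-L^2/\delta}$ and $t\ge e^{-L/\delta}$ if $g=3$.
\end{theorem}

There are three improvements. First, the alternative about small degrees has disappeared. Second, for triangle-free $H$ the rectangle has density polynomial in $\alpha$. This is the right order, as one sees for $H=C_4$ by planting a clique on $\alpha|\cX|$ vertices in a random graph. Third, a smaller rectangle comes with a larger increment. Kelley and Lyu~\cite{KL} introduced trade-offs of this kind for the grid norms that control triangles. For our application the decisive quantity is the rate $\kappa$. Proposition~\ref{prop:sharp} shows that its exponent $2/(g-2)$ cannot be lowered for any $H$ of girth $g$.

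\subsection{Bounds for binary systems of linear forms}

Kelley and Meka~\cite{KM} proved that a subset of $\{1,\dots,N\}$ with no non-trivial three-term progression has density at most $\exp(-\Omega(\log^{\theta}N))$ with $\theta=1/12$. Bloom and Sisask~\cite{BS} reached $\theta=1/9$, and Raghavan~\cite{Rag3} reached $\theta=1/6-o(1)$. For the equation $x+y+z=3w$, Schoen and Sisask~\cite{SS} had earlier obtained $\theta=1/5$. Behrend's construction~\cite{Beh} limits $\theta$ to $1/2$ in both problems.

A binary system may encode arbitrarily many equations at once. For such systems, \cite{FHHK} gives $\theta=1/16$, and $\theta=1/9$ when the underlying graph is $2$-degenerate. Beker~\cite{Bek} obtained $\theta=1/16$ for the closely related $k$-configurations. Our main result is as follows; the terms are defined in Section~\ref{sec:notation}.

\begin{theorem}[Bounds over finite abelian groups]\label{thm:main}
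Let $g$ be admissible, and let $\cL$ be a binary system whose underlying graph has girth at least $g$. Let $G$ be a finite abelian group of order coprime to the coefficients of $\cL$, and let $A\subseteq G$ be $\cL$-free. Then, as $|G|\to\infty$:
\begin{itemize}
\item[(i)] $\displaystyle |A|\le|G|\exp\Bigl(-(\log|G|)^{\frac{g-2}{2g-2}-o(1)}\Bigr)$.
\item[(ii)] If $G$ has bounded exponent, for instance if $G=\F_q^n$ with $q$ fixed, then
\[|A|\le|G|\exp\Bigl(-(\log|G|)^{1-\frac2g-o(1)}\Bigr).\]
\end{itemize}
\end{theorem}

Every binary system is covered by $g=3$. Up to $o(1)$, the exponents are these.
\[
\begin{array}{l|ccccc}
g&3&4&6&8&\to\infty\\ \hline
\text{all groups}&1/4&1/3&2/5&3/7&\to1/2\\
\F_q^n&1/3&1/2&2/3&3/4&\to1
\end{array}
\]

The proof has three steps.
\begin{enumerate}
\item (Counting.) If no rectangle as in Theorem~\ref{thm:graph} exists, then crossing an edge of $H$ multiplies the logarithm of the $L^2$ norm of a probability density by roughly $\kappa$. Balls of radius $(g-2)/2$ in $H$ are trees, and the influence of the boundary dies out on the way to the centre.
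\item (Almost periodicity.) If convolving a non-negative function with a set of density $e^{-D}$ retains an $e^{-\ell}$ fraction of its energy, then so, nearly, does convolving with a Bohr set of rank about $D+\ell$.
\item (Doubling.) Intersecting a dense rectangle with its translates squares its increment, unless the second step applies. Consequently, a set with no efficient increment on a Bohr set has no rectangle as in Theorem~\ref{thm:graph}.
\end{enumerate}

\subsection{Systems of large girth in the integers}

Theorem~\ref{thm:main} determines the best exponent valid for all systems of large girth.

\begin{corollary}
Let $0<\eps<1/2$, and let $\cL$ be a binary system of girth at least $3+1/\eps$. For large $N$, every $\cL$-free $A\subseteq\{1,\dots,N\}$ satisfies $|A|\le N\exp(-(\log N)^{1/2-\eps})$. For every $g\ge3$, some binary system of girth $g$ has $\cL$-free sets of size $N\exp(-O_g(\sqrt{\log N}))$.
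\end{corollary}

\begin{proof}
The translates of instances of $\cL$ form a lattice. It has some finite index $Q$ in the lattice of integer points of its rational span, and the latter is cut out by finitely many integer equations. Restrict $A$ to its most popular residue class modulo $Q$, and embed it in $\Z_P$ for a prime $P\in[CN,2CN]$, with $C=C(\cL)$ large. A translated instance modulo $P$ with entries in $A$ satisfies the equations over $\Z$. Its entries are congruent modulo $Q$, so it is a translated instance over $\Z$. Now apply Theorem~\ref{thm:main} with an even $g\ge2+1/\eps$.

For the second claim, take the forms $(g-1)(x_i-x_{i+1})$ for $1\le i<g$, together with $x_1-x_g$. Every translated instance solves $a_1+\dots+a_{g-1}=(g-1)a_g$, so Behrend's sphere construction applies.
\end{proof}

\paragraph{Layout of the paper.} Section~\ref{sec:graph} proves the counting lemma, and Section~\ref{sec:arith} proves Theorem~\ref{thm:main}. Section~\ref{sec:conc} shows that the counting lemma is sharp and describes what remains open.

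\subsection{Notation and terminology}\label{sec:notation}

Logarithms are natural, and random variables are set in bold. For a function on a finite set, $\|u\|_p=(\Ex|u|^p)^{1/p}$.

\paragraph{Systems of linear forms.} A system $\cL=(L_1,\dots,L_m)$ is \emph{binary} if each form is $\lambda x_u+\eta x_v$, with $u\ne v$ and non-zero integer \emph{coefficients} $\lambda,\eta$, and different forms use different pairs $\{u,v\}$. These pairs are the edges of the \emph{underlying graph}, whose girth we also call the girth of $\cL$. An \emph{instance} is a tuple $(L_1(x),\dots,L_m(x))$, and it is \emph{non-degenerate} if its entries are distinct. A set $A$ is \emph{$\cL$-free} if $A^m$ contains no tuple $(z+a_1,\dots,z+a_m)$ with $(a_1,\dots,a_m)$ a non-degenerate instance.

\section{Graph counting lemma}\label{sec:graph}

We work with weighted multipartite graphs. Given an admissible $g$ and parameters $L\ge1$ and $0<\delta\le1/6$, set
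\[
\kappa=\delta L^{-2/(g-2)},\qquad L_*=\begin{cases}L^2&g=3,\\ L&g\ge4.\end{cases}
\]

\begin{definition}[Spread kernels]\label{def:spread}
A kernel $W\colon\cX\times\cY\to[0,e^L]$ is \emph{spread} if $\Ex W\ge1-\delta$, and both $W$ and its transpose satisfy
\begin{equation}\label{eq:spread}
\Ex_{S\times T}W\le e^\delta s^{-\kappa}t^{-\delta}
\end{equation}
for all sets $S,T$ of densities $s\ge e^{-L_*/\delta}$ and $t>0$.
\end{definition}

\begin{theorem}[Counting lemma for kernels]\label{thm:kernel}
Let $H$ have $m$ edges and girth at least $g$, and let $\eps>0$. The following holds if $\delta$ is small enough in terms of $H,g,\eps$. For any $L\ge1$, any finite sets $\cX_v$, and any spread kernels $W_{uv}$ on $\cX_u\times\cX_v$, the count
\[t_H=\Ex\prod_{uv\in E(H)}W_{uv}(\bx_u,\bx_v)\]
satisfies $|t_H-1|<\eps$.
\end{theorem}

Theorem~\ref{thm:graph} is the case $W_{uv}=A/\alpha$. The bound $t\ge e^{-L/\delta}$ there is automatic, because $W_{uv}\le e^L$.

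\subsection{From rectangles to norms}

Write $Wu(y)=\Ex_{\bx}W(\bx,y)u(\bx)$, and let $W_{vu}$ be the transpose of $W_{uv}$. As in~\cite{KL}, a bound on rectangles gives an operator inequality.

\begin{lemma}\label{lem:norm}
If $W$ is spread, $1\le r\le1/(2\delta)$, and $u\ge0$, then
\[\|Wu\|_r\le e^{4\delta}\|u\|_1^{1-2\kappa}\|u\|_2^{2\kappa}+e^{-L_*/(3\delta)}\|u\|_2 .\]
\end{lemma}

\begin{proof}
Let $S$ have density $s\ge s_0=e^{-L_*/\delta}$. By \eqref{eq:spread}, the $i$th largest value of $W1_S$ is at most $e^\delta s^{1-\kappa}(i/|\cY|)^{-\delta}$. Hence
\[\|W1_S\|_r\le e^\delta s^{1-\kappa}(1-r\delta)^{-1/r}\le e^{3\delta}s^{1-\kappa}.\]

Normalize $\|u\|_1=1$ and put $N=\|u\|_2^2$. Write $u=\int_0^\infty1_{\{u>\theta\}}\,d\theta$, and let $s_\theta$ be the density of $\{u>\theta\}$. The levels with $s_\theta<s_0$ add up to a function of $L^1$ norm at most $\sqrt{s_0}\,\|u\|_2$. Since $W\le e^L$, their contribution is at most the second term of the claimed bound.

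The other levels contribute at most $e^{3\delta}\int s_\theta^{1-\kappa}d\theta$. The measure $s_\theta\,d\theta$ is a probability measure with mean $N/2$. By H\"older's and Jensen's inequalities,
\[
\int s_\theta^{1-\kappa}d\theta\le\Bigl(\int s_\theta\,(1+\theta/N)^{\frac{2\kappa}{1-\kappa}}d\theta\Bigr)^{1-\kappa}\Bigl(\int\frac{d\theta}{(1+\theta/N)^2}\Bigr)^{\kappa}\le(9N/4)^\kappa\le e^\delta N^\kappa.\qedhere
\]
\end{proof}

\paragraph{Setting up the induction.} In the rest of this section, $o(1)$ denotes a quantity tending to $0$ with $\delta$ at a rate depending only on $H$ and $g$. Put $r=2m+4$. For a spanning subgraph $F\subseteq H$, let $\nu_F$ be the measure on $\prod_v\cX_v$ with density $\prod_{uv\in E(F)}W_{uv}(x_u,x_v)$ relative to the uniform probability measure. Its mass is $t_F$. Let $F-w$ be $F$ with the edges at $w$ deleted.

We prove $t_H=1+o(1)$ by induction on $m$, so we may assume $t_F=1+o(1)$ for all $F\subsetneq H$. If $H$ is a matching, the claim follows from $1-\delta\le\Ex W_{uv}\le e^\delta$. Otherwise fix a vertex $v$ with neighbours $w_1,\dots,w_\Delta$, where $\Delta\ge2$. Put $\nu=\nu_{H-v}$, and let $H_i\subsetneq H$ be $H-v$ with the edge $w_iv$ restored.

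\subsection{Proof of Theorem~\ref{thm:kernel} for even $g$}

Write $g=2k+2$, so that $\kappa=\delta L^{-1/k}$. We use the message-passing recursion of belief propagation~\cite{MM}.

\paragraph{Messages.} Fix $F\subseteq H$ and a point $x=(x_w)_w$. For each edge $ww'$ of $H$ and $0\le j\le k$, define a function $\phi^j_{w\to w'}$ on $\cX_{w'}$ by
\[
\phi^0_{w\to w'}=W_{ww'}(x_w,\cdot),\qquad
\phi^{j+1}_{w\to w'}=W_{ww'}\Bigl(\frac{\Pi}{\|\Pi\|_1}\Bigr),\quad\text{where }\ \Pi=\prod_{i\in N_F(w)\setminus\{w'\}}\phi^j_{i\to w}.
\]
If $\Pi=0$, read $\Pi/\|\Pi\|_1$ as the constant $1$.

For $j\le k$, the ball of radius $j$ about $w$ in $F$ induces a tree, and every non-backtracking walk of length $j+1$ from $w$ ends outside it. So the messages $\phi^j_{i\to w}$, for $i\in N_F(w)$, depend only on the variables outside the ball. Condition $\nu_{F-w}$ on those variables. The neighbours' variables $\bx_i$ become independent, and integrating each branch from its leaves shows that $\Ex W_{iw}(\bx_i,\cdot)=\phi^j_{i\to w}$. Therefore, for every event $\cE$ determined by the variables outside the ball,
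\begin{equation}\label{eq:cavity}
\nu_F(\cE)=\int_\cE\ \Bigl\|\prod_{i\in N_F(w)}\phi^j_{i\to w}\Bigr\|_1\,d\nu_{F-w}.
\end{equation}

The normalizing factors $\|\Pi\|_1$ can be tiny. The point of the next claim is that such configurations carry little weight. Put $\ell_j=\delta^{-1/2}L^{1-j/k}$ for $0\le j<k$, and $\ell_k=\delta^{1/3}$.

\begin{claim}\label{claim:messages}
For every $F\subseteq H$, every edge $ww'$ of $H$, and $0\le j\le k$, the event $\|\phi^j_{w\to w'}\|_r>e^{\ell_j}$ has $\nu_F$-measure $o(1)$.
\end{claim}

\begin{proof}
For $j=0$ the event is empty. Assume the claim for some $j<k$, and let $\Pi$ be as above. Outside a set of $\nu_F$-measure $o(1)$,
\begin{equation}\label{eq:good}
\|\phi^j_{i\to w}\|_r\le e^{\ell_j}\quad\text{for all }i\in N_F(w),
\end{equation}
and then $\|\Pi\|_2\le e^{m\ell_j}$. Let $\cE$ be the event that \eqref{eq:good} holds and $\|\Pi\|_1\le e^{-(2m+6)\ell_j}$. On $\cE$ the integrand in \eqref{eq:cavity} is at most $e^{-\ell_j}$. This is clear if $w'\notin N_F(w)$, and otherwise
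\[
\|\Pi\,\phi^j_{w'\to w}\|_1\le\|\Pi\|_1^{1/3}\|\Pi\|_2^{2/3}\|\phi^j_{w'\to w}\|_3\le e^{-\ell_j}.
\]
If $w$ is isolated in $F$, then $\cE$ is empty. If not, then $F-w\subsetneq H$, and $\nu_F(\cE)\le e^{-\ell_j}t_{F-w}=o(1)$.

So, outside a set of measure $o(1)$, the density $\Pi/\|\Pi\|_1$ has $L^2$ norm at most $e^{(3m+6)\ell_j}$. For small $\delta$, Lemma~\ref{lem:norm} gives
\[\|\phi^{j+1}_{w\to w'}\|_r\le\exp\bigl(4\delta+(6m+12)\kappa\ell_j\bigr)+\delta\le e^{\ell_{j+1}}.\qedhere\]
\end{proof}

Put $\phi_i=\phi^k_{w_i\to v}$. The recursion defining $\phi_i$ never returns to $v$, so these messages are the same for all $F$ between $H-v$ and $H$. Let $D_i=\|\phi_i\|_1$ and $P=\|\prod_i\phi_i\|_1$, and let $\cE$ be the event that $\|\phi_i\|_r>e^{\ell_k}$ for some $i$. Apply \eqref{eq:cavity} and Claim~\ref{claim:messages} to $H$, to $H_i$, and to $H-v$. They give
\[
\int P\,d\nu=t_H,\qquad\int D_i\,d\nu=1+o(1),\qquad\int_\cE(1+P+D_i)\,d\nu=o(1).
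\]
Off $\cE$ we have $D_i\le\|\phi_i\|_r\le1+o(1)$, and hence $\int_{\cE^c}|1-D_i|\,d\nu=o(1)$. Off $\cE$ we also have
\[\|\phi_i-1\|_2^2\le2(1-D_i)+o(1)\qquad\text{and}\qquad|P-1|\le2\sum_i\|\phi_i-1\|_2,\]
the latter by telescoping. By Cauchy--Schwarz, $\int_{\cE^c}|P-1|\,d\nu=o(1)$. Thus $t_H=1+o(1)$.\qed

\subsection{Proof of Theorem~\ref{thm:kernel} for $g=3$}

Here $\kappa=\delta/L^2$. As in~\cite{KLM,FHHK}, we combine grid norms with the positivity argument of Kelley and Meka.

\begin{proposition}[{\cite[Proposition 5.7]{KM}}]\label{prop:KM}
Suppose that a real function $\Phi$ has non-negative odd moments, and that $\|\Phi\|_p\ge\xi$, with $p$ even and $0<\xi\le1/2$. Then $\|1+\Phi\|_{p'}\ge1+\xi/2$ for every integer $p'\ge2p/\xi$.
\end{proposition}

Let $p=2\lceil\delta^{-1/5}L\rceil$ and $p'=p\lceil\delta^{-1/5}\rceil$. The measure $\nu$ has density at most $e^{mL}$ and mass $1+o(1)$. By H\"older's inequality, for every function $h$,
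\begin{equation}\label{eq:holder}
\int|h|\,d\nu\le(1+o(1))\|h\|_p.
\end{equation}

\paragraph{Grid norms.} For a kernel $J$ on $\cX\times\cX_v$, put
\[\|J\|_{U(a,q)}=\Bigl(\Ex_{\bz_1,\dots,\bz_q}\Bigl|\Ex_{\bx}\prod_{j\le q}J(\bx,\bz_j)\Bigr|^a\Bigr)^{1/(aq)}.\]
If $q$ is even and $\sum_i1/a_i\le1$, then expanding the $q$th power and applying H\"older's inequality gives
\begin{equation}\label{eq:grid}
\Bigl\|\Ex_{\bz}\prod_iJ_i(x_i,\bz)\Bigr\|_q\le\prod_i\|J_i\|_{U(a_i,q)}.
\end{equation}
Write $W_i=W_{w_iv}$. We claim that
\begin{equation}\label{eq:gridbound}
\|W_i\|_{U(r,q)}\le1+o(1)\qquad\text{for all }q\le p'.
\end{equation}
Put $N_q=\|W_i\|_{U(r,q)}^q$ and $N_0=1$. Apply Lemma~\ref{lem:norm} to $u=\prod_{j\le q}W_i(\cdot,z_j)\le e^{qL}$, and take the $L^r$ norm over $z_1,\dots,z_q$. Since $qL=O(\delta^{-2/5}L^2)$, this gives
\[N_{q+1}\le e^{4\delta+2\kappa qL}N_q^{1-2\kappa}+\delta\le(1+o(1))\max(1,N_q),\]
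which proves \eqref{eq:gridbound}.

\paragraph{Degrees.} Let $D_i=\Ex_{\bz}W_i(x_{w_i},\bz)$ and $P=\Ex_{\bz}\prod_iW_i(x_{w_i},\bz)$. Then $\int P\,d\nu=t_H$ and $\int D_i\,d\nu=t_{H_i}=1+o(1)$. By \eqref{eq:holder}--\eqref{eq:gridbound}, both $\int D_i^2\,d\nu$ and $\int P^2\,d\nu$ are at most $1+o(1)$. In particular, $\int(D_i-1)^2\,d\nu=o(1)$. So there is $\tau=o(1)$ for which the event $\cE=\{\max_i|D_i-1|>\tau\}$ has $\nu(\cE)=o(1)$. By Cauchy--Schwarz, $\int_\cE P\,d\nu=o(1)$.

\paragraph{Positivity.} Let $J_i(x,z)=W_i(x,z)-D_i(x)$ if $|D_i(x)-1|\le\tau$, and $J_i(x,z)=0$ otherwise. Put $\Phi(x,x')=\Ex_{\bz}J_i(x,\bz)J_i(x',\bz)$. Then $\Ex\Phi^q=\|J_i\|_{U(2,q)}^{2q}\ge0$ for all $q$, and
\[|1+\Phi(x,x')|\le\max\bigl(1,\Ex_{\bz}W_i(x,\bz)W_i(x',\bz)\bigr)+3\tau .\]
By \eqref{eq:grid} and \eqref{eq:gridbound}, $\|1+\Phi\|_{p'}\le2^{1/p'}(1+o(1))=1+o(1)$. As $p'/p\to\infty$, Proposition~\ref{prop:KM} forces $\|J_i\|_{U(2,p)}=o(1)$. Off $\cE$,
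\[
P-\prod_iD_i=\sum_i\Bigl(\prod_{j<i}D_j\Bigr)\Ex_{\bz}\Bigl[J_i(x_{w_i},\bz)\prod_{j>i}W_j(x_{w_j},\bz)\Bigr].
\]
The right side has $L^p$ norm $o(1)$, by \eqref{eq:grid} with exponents $2,r,\dots,r$. Now \eqref{eq:holder} gives $\int_{\cE^c}P\,d\nu=1+o(1)$, and so $t_H=1+o(1)$.\qed

\section{Bounds for binary systems}\label{sec:arith}

We turn to Theorem~\ref{thm:main}. In this section $|G|$ is large in terms of all fixed parameters, and
\[M=\log|G|,\qquad K=\exp\bigl((\log\log M)^3\bigr).\]
Thus $K=M^{o(1)}$, and $K$ exceeds every fixed power of $\log M$.

\subsection{Preliminaries}

Convolution, inner products, and the norm $\|\cdot\|$ on $G$ use counting measure. We write $\mu_S=1_S/|S|$ for a set $S$, and $\mu_{\bx}$ for the law of $\bx$. Entropy, mutual information, and relative entropy are denoted by $\HH$, $\II$, and $\KL$. We use Gibbs' inequality
\[\log\Ex_\pi e^h\ge\Ex_{\pi'}h-\KL(\pi'\|\pi),\]
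in which equality holds when $\pi'\propto e^h\pi$.

\paragraph{Bohr sets.} For a non-empty set $\Gamma$ of characters, $B=\Bohr(\Gamma,\tau)$ consists of the $x\in G$ with $|\chi(x)-1|\le\tau$ for all $\chi\in\Gamma$. Its \emph{rank} is $d=|\Gamma|$ and its \emph{width} is $\tau$. Put $B_\rho=\Bohr(\Gamma,\rho\tau)$. We call $B$ \emph{regular} if $\bigl||B_{1+\rho}|-|B|\bigr|\le100d|\rho||B|$ whenever $|\rho|\le1/(100d)$.

The following facts are standard; see~\cite[Section 4.4]{TV}. Some $B_\rho$ with $\rho\in[\frac12,1]$ is regular. If $\tau\le2$, then $|B|\ge(\tau/8)^d|G|$. If $\lambda$ is coprime to $|G|$, then $\lambda\cdot B=\{\lambda x:x\in B\}$ is a Bohr set of the same rank and width, and it is regular if $B$ is.

For each $B$, fix a regular dilate $B^-=B_\rho$ with $\rho\in[\frac12M^{-5},M^{-5}]$. If $B$ is regular of rank at most $M^2$, then
\begin{equation}\label{eq:reg}
|B+B^-+B^-|\le(1+200M^{-3})|B|.
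\end{equation}
We also need Sanders' local form of Chang's lemma.

\begin{lemma}[{\cite[Proposition 5.3]{SS}}]\label{lem:chang}
Let $B=\Bohr(\Gamma,\tau)$ be regular of rank $d$. Let $Z\subseteq B$ satisfy $|Z|\ge e^{-D}|B|$ with $D\ge1$, and let $0<\xi\le1$. There are $\Gamma'\supseteq\Gamma$ of size $d+O(D)$ and $\tau'=\Omega(\tau\xi/(d^2D))$ such that $|\chi(x)-1|\le\xi$ for all $x\in\Bohr(\Gamma',\tau')$ and all characters $\chi$ with $|\Ex_Z\chi|\ge1/2$.
\end{lemma}

\subsection{Almost periodicity}

\begin{theorem}[Almost periodicity]\label{thm:ap}
Let $B$ be regular of rank $d\le M^2$ and width $\tau$, and let $0\le D,\ell\le M^2$. Suppose that $S$ lies in a translate of $B$, that $|S|\ge e^{-D}|B|$, and that $\psi\colon G\to[0,\infty)$ satisfies
\[\|\psi*\mu_S\|^2\ge e^{-\ell}\|\psi\|^2>0.\]
Then there is a regular Bohr set $B^*\subseteq B^-$, of rank at most $d+K(D+\ell+1)$ and width at least $e^{-K}\tau$, such that
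\[\|\psi*\mu_{B^*}\|^2\ge\exp\Bigl(-\ell-\frac{\ell+1}{\log^2M}\Bigr)\|\psi\|^2.\]
\end{theorem}

We will drive $\ell$ down to nearly zero in a few rounds and then apply Lemma~\ref{lem:chang}. Each round studies the minimizer of an entropy functional, a strategy used in~\cite{GGMT,RagF}. The minimizer is a Gibbs measure; such measures enter almost periodicity in~\cite{HKL}, following Lee. Almost periods come from Croot--Sisask sampling~\cite{CS}, in a distributional form close to Fei's~\cite{Fei}. We analyse the sampling by the correlation-rounding argument of~\cite{Mon,RT}.

\paragraph{Transport costs.} For a strictly positive $\psi$, define
\[\psi_x=\frac{\psi(\cdot-x)}{\|\psi\|},\qquad c(x-y)=-\log\langle\psi_x,\psi_y\rangle\ge0,\qquad \ell(\bx)=-\log\frac{\|\psi*\mu_{\bx}\|^2}{\|\psi\|^2}.\]
The \emph{tilted pair} $(\bx_1,\bx_2)$ of $\bx$ has law proportional to $\mu_{\bx}(x_1)\mu_{\bx}(x_2)e^{-c(x_1-x_2)}$. The equality case of Gibbs' inequality reads
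\begin{equation}\label{eq:tilt}
\Ex c(\bx_1-\bx_2)+\II(\bx_1;\bx_2)+2\KL(\bx_1\|\bx)=\ell(\bx).
\end{equation}

Fix laws $\mu_{\bx},\mu_{\by}$ and an integer $j\ge1$. By Sinkhorn's theorem~\cite{Sin}, the rows and columns of a positive matrix can be rescaled to have any prescribed positive marginals. So there are positive $a,b$ such that
\begin{equation}\label{eq:sinkhorn}
\pi(x,y)=a(x)b(y)e^{-jc(x-y)}\mu_{\bx}(x)\mu_{\by}(y)
\end{equation}
is a coupling of the two laws. For any coupling $\pi'$ we have
\[j\Ex c(\bx-\by)+\II(\bx;\by)=\KL(\pi'\|\pi)+\Ex\log a(\bx)+\Ex\log b(\by).\]
Hence $\pi$ is the unique minimizer of the left side. If the two laws agree, then $\pi$ is symmetric, and we may take $a=b$.

Let $\cW(\psi,\bt)\ge0$ be this minimum when $j=1$ and both laws are $\mu_{\bt}$. The corresponding weight $a$ satisfies
\begin{equation}\label{eq:weight}
\|\Ex a(\bt)\psi_{\bt}\|=1,\qquad2\Ex\log a(\bt)=\cW(\psi,\bt).
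\end{equation}

\begin{lemma}[Dependent random choice]\label{lem:drc}
Let $(\bx,\by)$ have any joint law, let $j\ge1$ be an integer, and put $E=\Ex c(\bx-\by)+\II(\bx;\by)/j$. There are $\bx',\by',\bz$ such that $\bx'$ and $\by'$ have the laws of $\bx$ and $\by$, are independent given $\bz$, and satisfy
\[\Ex c(\bx'-\by')\le E,\qquad\II(\bx';\bz)+\II(\by';\bz)\le2jE.\]
\end{lemma}

\begin{proof}
Let $(\bx',\by')$ have the law \eqref{eq:sinkhorn}, so that $j\Ex c(\bx'-\by')+\II(\bx';\by')\le jE$. For $z\in G^j$, put $\Psi_x(z)=\prod_i\psi_x(z_i)$. Given $(\bx',\by')=(x,y)$, draw $\bz$ from the probability distribution $e^{jc(x-y)}\Psi_x\Psi_y$. The joint law is a function of $(x,z)$ times a function of $(y,z)$, which gives the conditional independence.

The relative entropies of $e^{jc(x-y)}\Psi_x\Psi_y$ from the probability distributions $\Psi_x^2$ and $\Psi_y^2$ add up to $2jc(x-y)$. Hence
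\[\II(\bz;\by'\mid\bx')+\II(\bz;\bx'\mid\by')\le2j\Ex c(\bx'-\by').\]
By conditional independence, $\II(\by';\bz)=\II(\bx';\by')+\II(\bz;\by'\mid\bx')$, and likewise for $\bx'$. Adding these two identities finishes the proof.
\end{proof}

\begin{lemma}[Main technical lemma]\label{lem:round}
Let $\psi>0$, let $B$ be regular of rank at most $M^2$, and let $\bt$ take values in $B$. Suppose that
\[\cW(\psi,\bt)\le\ell,\qquad\log|B|-\HH(\bt)\le D,\]
where $1/M\le\ell\le D$ and $D\ge1$. Let $\Lambda\ge2$ be an integer, and put $u=\ell+7D/\Lambda$. Then there are a random variable $\bx$ in $G$ and a random variable $\bt'$ in $B^-$ such that, for an absolute constant $C$,
\[\ell(\bx)\le u,\qquad\cW(\psi*\mu_{\bx},\bt')\le\frac{Cu}{\Lambda},\qquad\log|B^-|-\HH(\bt')\le C\Lambda u\log\Lambda .\]
\end{lemma}

\begin{proof}
Let $|x|_B=\inf\{\rho:x\in B_\rho\}$, and let $\beta$ be the probability measure on $G$ proportional to $\exp(-100M^3\max(|x|_B-1,0))$. By regularity, the normalizing constant is at most $2|B|+|G|e^{-M}\le3|B|$. Translation by an element of $B^-$ changes $\log\beta$ by at most $1/M\le u$. Put $\DD(\bx)=\KL(\mu_{\bx}\|\beta)$ and
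\[\cP(\lambda)=\min_{\bx,\by\text{ independent}}\bigl[\lambda\Ex c(\bx-\by)+\DD(\bx)+\DD(\by)\bigr]\qquad(\lambda\ge0).\]
This function is concave and non-decreasing, with $\cP(0)=0$. Conditioning on $\bz$ in Lemma~\ref{lem:drc} raises $\DD(\bx')$ by $\II(\bx';\bz)$ on average, and similarly for $\by'$. So for \emph{every} pair $(\bx,\by)$, independent or not, and every integer $j\ge1$,
\begin{equation}\label{eq:star}
\cP(\lambda)\le(\lambda+2j)\Bigl(\Ex c(\bx-\by)+\frac{\II(\bx;\by)}j\Bigr)+\DD(\bx)+\DD(\by).
\end{equation}
The optimal coupling of $\bt$ with itself gives $\cP(\Lambda)\le(\Lambda+2)\ell+2(D+\log3)\le\Lambda u$. By concavity, $\cP(\lambda)\le\lambda u$ for $\lambda\ge\Lambda$, and $\cP(\Lambda+1)-\cP(\Lambda)\le u$. By telescoping, some integer $\lambda\in(\Lambda,2\Lambda]$ satisfies
\[2\cP(\lambda)-\cP(\lambda-1)-\cP(\lambda+1)\le u/\Lambda .\]
Fix this $\lambda$ and a minimizing pair $\bx,\by$, and put $c_0=\Ex c(\bx-\by)\le u$. Since $\cP(\lambda-1)\le\cP(\lambda)-c_0$, we have
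\begin{equation}\label{eq:smooth}
\cP(\lambda+1)\ge\cP(\lambda)+c_0-u/\Lambda .
\end{equation}

\paragraph{Stage 1: The energies of the minimizers.} We show that
\begin{equation}\label{eq:energies}
2c_0-8u/\Lambda\le\ell(\bx)+\ell(\by)\le2c_0 .
\end{equation}
The upper bound follows from $e^{-c_0}\le\langle\Ex\psi_{\bx},\Ex\psi_{\by}\rangle$ and Cauchy--Schwarz.

For the lower bound, let $(\bx_1,\bx_2)$ be the tilted pair of $\bx$, independent of $\by$. Put $k=\KL(\bx_1\|\bx)$ and $c_1=\Ex c(\bx_1-\by)$. By minimality, $\mu_{\bx}(x)\propto\beta(x)e^{-\lambda\Ex c(x-\by)}$, and therefore
\[\lambda c_1+\DD(\bx_1)=\lambda c_0+\DD(\bx)+k.\]
Testing $\cP(\lambda+1)$ on $(\bx_1,\by)$ gives $\cP(\lambda+1)\le\cP(\lambda)+k+c_1$. With \eqref{eq:smooth}, this yields $c_0-c_1\le k+u/\Lambda$, and so
\[\DD(\bx_1)\le\DD(\bx)+(\lambda+1)k+\lambda u/\Lambda.\]
Now apply \eqref{eq:star} to $(\bx_1,\bx_2)$ with $j=1$, and use \eqref{eq:tilt}:
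\[\cP(\lambda)\le(\lambda+2)(\ell(\bx)-2k)+2\DD(\bx_1)\le(\lambda+2)\ell(\bx)+2\DD(\bx)+2\lambda u/\Lambda .\]
Adding the same inequality for $\by$ gives $2\lambda c_0\le(\lambda+2)(\ell(\bx)+\ell(\by))+4\lambda u/\Lambda$. Together with the upper bound, this proves \eqref{eq:energies}.

\paragraph{Stage 2: Sampling.} For $\bz$ in $B^-$ independent of $(\bx,\by)$, put
\[s(\bz)=\II(\bz;\bx+\bz)+\II(\bz;\by+\bz),\qquad\iota(\bz)=\II(\bx+\bz;\by+\bz).\]
As $\II(\bz;\bx+\bz)=\HH(\bx+\bz)-\HH(\bx)$ and $\beta$ is nearly invariant under $B^-$,
\[0\le\DD(\bx+\bz)+\DD(\by+\bz)\le\DD(\bx)+\DD(\by)-s(\bz)+2u.\]
In particular, $s(\bz)\le3\lambda u$. The pair $(\bx+\bz,\by+\bz)$ has the same difference as $(\bx,\by)$. Applying \eqref{eq:star} to it gives
\begin{equation}\label{eq:key}
s(\bz)\le2jc_0+\Bigl(\frac\lambda j+2\Bigr)\iota(\bz)+2u\le4ju+\frac{3\lambda}j\,\iota(\bz)\qquad(1\le j\le\lambda).
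\end{equation}

Now take $\bz$ uniform on $B^-$, and observe $\bo_i=(\bx^{(i)}+\bz,\by^{(i)}+\bz)$ for independent copies $\bx^{(i)},\by^{(i)}$ of $\bx,\by$. Let $s_n$ and $\iota_n$ be the averages of $s$ and $\iota$ over the conditional laws of $\bz$ given $\bo_1,\dots,\bo_n$. Observing $\bx^{(n+1)}+\bz$ lowers the conditional entropy of $\by+\bz$ by $\iota_n$. This and subadditivity of entropy give
\[s_{n+1}\le s_n-\iota_n,\qquad\II(\bz;\bo_{n+1}\mid\bo_1,\dots,\bo_n)\le s_n .\]
Inequality \eqref{eq:key} is linear, so it holds for $s_n$ and $\iota_n$. If $s_n\ge16u$, then $j=\lceil s_n/(8u)\rceil\le\lambda$ gives $\iota_n\ge s_n^2/(96\lambda u)$, and hence $1/s_{n+1}\ge1/s_n+1/(96\lambda u)$. It follows that
\[s_n\le\frac{96\lambda u}{n+1}\qquad(0\le n\le2\lambda).\]
So some $n\in[\lambda,2\lambda)$ has $\iota_n\le s_\lambda/\lambda\le96u/\lambda$, while $\II(\bz;\bo_1,\dots,\bo_n)=O(\lambda u\log\lambda)$. By Markov's inequality, one of the conditional laws is that of a variable $\bt'$ with
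\[\iota(\bt')=O(u/\Lambda),\qquad\log|B^-|-\HH(\bt')=O(\Lambda u\log\Lambda).\]

\paragraph{Stage 3: The new transport cost.} Let $a$ and $b$ be the weights in \eqref{eq:weight} for $(\psi*\mu_{\bx},\bt')$ and $(\psi*\mu_{\by},\bt')$. Let $\bt''$ be an independent copy of $\bt'$. By Cauchy--Schwarz,
\[\Ex\bigl[a(\bt')b(\bt'')e^{-c(\bx+\bt'-\by-\bt'')}\bigr]\le e^{-(\ell(\bx)+\ell(\by))/2}.\]
The left side is unchanged if we replace $a(\bt')$ and $b(\bt'')$ by their conditional expectations given $\bx+\bt'$ and $\by+\bt''$. Apply Gibbs' inequality with $\pi'$ the law of $(\bx+\bt',\by+\bt')$, and then Jensen's inequality. The logarithm of the left side is thus at least
\[\Ex\log a(\bt')+\Ex\log b(\bt')-c_0-\iota(\bt').\]
By \eqref{eq:weight} and \eqref{eq:energies},
\[\cW(\psi*\mu_{\bx},\bt')+\cW(\psi*\mu_{\by},\bt')\le2c_0-\ell(\bx)-\ell(\by)+2\iota(\bt')=O(u/\Lambda).\]
Both terms on the left are non-negative. After exchanging $\bx$ and $\by$ if necessary, \eqref{eq:energies} gives $\ell(\bx)\le u$.
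\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ap}]
We may assume $S\subseteq B$. We may also assume $\psi>0$, by an arbitrarily small perturbation, since the estimates below have room to spare. Let $\bt$ be the first coordinate of the tilted pair of a uniform element of $S$. By \eqref{eq:tilt}, $\cW(\psi,\bt)\le\ell_0:=\ell$ and $\log|B|-\HH(\bt)\le D_0:=D+\ell+1$.

Put $h=\log^3M$. As long as $\ell_i>1/h$, apply Lemma~\ref{lem:round} with $\Lambda=\lceil hD_i/\ell_i\rceil$, and replace $(\psi,\bt,B)$ by $(\psi*\mu_{\bx},\bt',B^-)$. Here $u\le(1+7/h)\ell_i$. Provided that $D_i\le M^3$, we have $\log\Lambda\le4\log M$, and we may take
\[\ell_{i+1}=\frac{2C\ell_i^2}{hD_i},\qquad D_{i+1}=h^2D_i.\]
Then $\ell_i/D_i\le2^{1-2^i}$ and $\ell_{i+1}\le2^{-2^i}\ell_i$. So the process stops after $O(\log\log M)$ rounds. Throughout, $D_i\le\sqrt K D_0\le M^3$. The values of $u$ add up to at most $\ell+O(\ell/h)$.

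We end with a function $\phi$, obtained by convolving the original $\psi$ with a probability measure, and a variable $\bt$ in a regular dilate $B'$ of $B$. They satisfy
\[\|\phi\|^2\ge e^{-\ell-O(\ell/h)}\|\psi\|^2,\qquad\cW(\phi,\bt)\le1/h,\qquad\log|B'|-\HH(\bt)\le\sqrt KD_0 .\]
By Gibbs' inequality, $\|\Ex\phi_{\bt}\|^2\ge e^{-1/h}$, so $\Ex\langle\phi_{t_0},\phi_{\bt}\rangle\ge1-1/h$ for some $t_0$. The set
\[Z=\{t\in B':\langle\phi_{t_0},\phi_t\rangle\ge1-2/h\}\]
contains $\bt$ with probability at least $1/2$. Hence $\HH(\bt)\le\log2+\frac12\log|Z|+\frac12\log|B'|$, which gives $\log(|B'|/|Z|)\le2\sqrt KD_0+2$.

Let $\omega\propto|\widehat\phi|^2$ be the spectral probability measure of $\phi$. Averaging over $Z$ gives $\sum_\chi\omega(\chi)|\Ex_Z\chi|\ge1-2/h$. So the characters with $|\Ex_Z\chi|\ge1/2$ have $\omega$-measure at least $1-4/h$. Apply Lemma~\ref{lem:chang} with $\xi=1/h$, and shrink the resulting Bohr set to a regular $B^*\subseteq B^-$. Its rank is $d+O(\sqrt KD_0)$, and its width is at least $M^{-O(\log\log M)}\tau$. Finally, by Parseval,
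\[\|\psi*\mu_{B^*}\|^2\ge\|\phi*\mu_{B^*}\|^2\ge(1-6/h)\|\phi\|^2\ge e^{-\ell-O((\ell+1)/h)}\|\psi\|^2.\qedhere\]
\end{proof}

\subsection{Counting lemma over abelian groups}

Fix an admissible $g$ and constants $0<\delta\le1/6$ and $0<\gamma\le10^{-5}\delta^2$. Let
\[1\le L\le M^{1-2/g},\qquad\kappa=\delta L^{-2/(g-2)},\qquad R=K^2/\kappa .\]
Let $\cB_n$ be the family of regular Bohr sets of rank at most $1+nR$ and width in $[e^{-2Kn},2]$. Note that $G\in\cB_0$. Applying $B\mapsto B^-$ a bounded number of times takes $\cB_n$ into $\cB_{n+1}$. As $L/\kappa\le M/\delta$, the members of $\cB_n$ with $n\le4L/\gamma$ have rank at most $M^2$. We apply \eqref{eq:reg} only to such sets, and we bound its factor by $e^\gamma$.

\begin{definition}[Algebraic spreadness]
A function $f\colon G\to[0,e^L]$ is \emph{algebraically spread at level $n_0$}, where $n_0\le L/\gamma$, if $\|f*\mu_B\|_\infty\le e^{\gamma n}$ for all $n\ge0$ and all $B\in\cB_{n_0+n}$.
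\end{definition}

Write $\Sigma(S,T)=\sum_{x\in S,y\in T}f(x+y)$ and $f(S,T)=\Sigma(S,T)/(|S||T|)$.

\begin{proposition}\label{prop:rect}
If $f$ is algebraically spread at level $n_0$, then for all non-empty $S,T\subseteq G$, all $n\ge0$, and all $B\in\cB_{n_0+n}$,
\[f(S,T)\le e^{\delta/2+\gamma n}\Bigl(\frac{|S+B|}{|S|}\Bigr)^\kappa\Bigl(\frac{|T+B|}{|T|}\Bigr)^\delta .\]
\end{proposition}

\begin{proof}
For $\theta\in[\frac12,1]$, let $\cV(\theta)$ be the maximum, over all such $S,T,n,B$, of
\[\log f(S,T)-\theta\Bigl(\kappa\log\frac{|S+B|}{|S|}+\delta\log\frac{|T+B|}{|T|}\Bigr)-\gamma n .\]
Then $\cV$ is non-increasing and at most $L$. Suppose, for a contradiction, that $\cV(1)>\delta/2$. Put $J=\lceil\log_2(2L/\delta)\rceil=O(\log M)$. By pigeonholing, some $\theta\in[\frac12+\frac1{2J},1]$ has $\cV(\theta-\frac1{2J})\le2\cV(\theta)$. Set
\[V=\cV(\theta)\in[\delta/2,L],\qquad a=\theta\kappa,\qquad b=\theta\delta\ge a .\]
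For all $S,T,j$ and $E\in\cB_{n_0+j}$, we have
\begin{equation}\label{eq:max}
\Sigma(S,T)\le e^{V+\gamma j}\,|S|^{1-a}|S+E|^a\,|T|^{1-b}|T+E|^b .
\end{equation}
Equality holds for some $S_0,T_0$, with $j=n\le L/\gamma$ and $E=B$, say.

\paragraph{Stage 1: Localizing.} Among non-empty sets $S$ in a translate of $B^-$ and $T$ in a translate of $B$, choose a pair maximizing
\[N=\frac{\Sigma(S,T)}{|S|^{1-a}|B^-|^a\,|T|^{1-b}|B|^b}.\]
We have $1_{T_0}=|B|^{-1}\sum_y1_{T_0\cap(y+B)}$, and the sum has $|T_0+B|$ non-zero terms. By H\"older's inequality,
\[|B|^{-1}\sum_y|T_0\cap(y+B)|^{1-b}|B|^b\le|T_0|^{1-b}|T_0+B|^b.\]
Decomposing $S_0$ in the same way with $B^-\subseteq B$, we find $N\ge e^{V+\gamma n}$. With $D_S=\log(|B^-|/|S|)$ and $D_T=\log(|B|/|T|)$, this says
\begin{equation}\label{eq:local}
\log f(S,T)\ge V+\gamma n+aD_S+bD_T .
\end{equation}
Put $E=(B^-)^-\in\cB_{n_0+n+1}$, so that $|S+E|\le e^\gamma|B^-|$ and $|T+E|\le e^\gamma|B|$. Testing $\cV(\theta-\frac1{2J})$ on $(S,T,n+1,E)$ gives $2V\ge V+(\kappa D_S+\delta D_T)/(2J)-2\gamma$. Hence
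\begin{equation}\label{eq:cost}
\kappa D_S+\delta D_T\le4JV .
\end{equation}

\paragraph{Stage 2: Doubling.} Let $S_z=S\cap(S+z)$ and $T_z=T\cap(T-z)$, so that $(1_S*1_T)^2=\sum_z1_{S_z}*1_{T_z}$. The set $S+T$ lies in a translate $U$ of $B+B^-$. Since $1_U\le1_{U+B^-}*\mu_{B^-}$, spreadness gives $\sum_Uf\le e^{\gamma(n+2)}|B|$. By Cauchy--Schwarz and \eqref{eq:max},
\begin{align*}
\Sigma(S,T)^2&\le e^{\gamma(n+2)}|B|\sum_z\Sigma(S_z,T_z)\\
&\le e^{V+\gamma(2n+4)}|B|^{1+b}\sum_z|S_z+E|^a\,|S_z|^{b-a}\,(|S_z||T_z|)^{1-b}.
\end{align*}
Define $\cE$ by $\|1_T*\mu_S\|^2=e^{\cE}|T|^2/|B|$. Then
\[\sum_z|S_z+E|\le|S+E|^2\le e^{2\gamma}|B^-|^2,\qquad\sum_z|S_z|=|S|^2,\qquad\sum_z|S_z||T_z|=\frac{e^{\cE}|S|^2|T|^2}{|B|}.\]
H\"older's inequality now yields
\[2\log f(S,T)\le V+\gamma(2n+5)+2aD_S+2bD_T+(1-b)\cE .\]
Comparing with \eqref{eq:local}, we get $(1-b)\cE\ge V-5\gamma$, and so $\cE\ge V/2$.

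\paragraph{Stage 3: A smaller Bohr set.} Apply Theorem~\ref{thm:ap} to $\psi=1_T$, the set $S$, and the Bohr set $B^-$, with $\ell=D_T-\cE\in[0,D_T]$. By \eqref{eq:cost},
\[D_S+\ell\le4JV/\kappa\le M^2,\qquad K(D_S+\ell+1)\le VR,\qquad\frac{\ell+1}{\log^2M}\le\frac V4 .\]
We obtain $B^*\subseteq E$ such that $B^*$ and $(B^*)^-$ lie in $\cB_{n_0+n+\lceil V\rceil}$. The function $w=e^{D_T}1_T*\mu_{B^*}$ is supported on a translate $Y$ of $B+B^-$, and
\begin{equation}\label{eq:w}
\sum w=|B|,\qquad\sum w^2\ge e^{V/4}|B|,\qquad|B|\le|Y|\le e^\gamma|B| .
\end{equation}
Let $T(y)=T\cap(y+B^*)$, a set of size $e^{-D_T}w(y)|B^*|$. Apply \eqref{eq:max} with the Bohr set $(B^*)^-$, and compare with \eqref{eq:local}. Whenever $w(y)>0$,
\begin{equation}\label{eq:pieces}
f(S,T(y))\le e^{\xi}w(y)^{-b}f(S,T),\qquad\text{where }\xi=\gamma(V+2)\le10^{-4}bV .
\end{equation}

By the maximality of $N$, deleting a point from $T$ multiplies $\Sigma(S,T)$ by at most $(1-1/|T|)^{1-b}\le1-(1-b)/|T|$. So every non-empty $T'\subseteq T$ satisfies $f(S,T')\ge(1-b)f(S,T)\ge e^{-2b}f(S,T)$. With \eqref{eq:pieces}, this gives $\log w\le2+10^{-4}V$. Since $\max w\ge e^{V/4}$ by \eqref{eq:w}, we conclude that $V\le10$ and $w\le e^3$.

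Finally, $\sum_yw(y)f(S,T(y))=|B|f(S,T)$, so \eqref{eq:pieces} gives $\sum w^{1-b}\ge(1-\xi)|B|$. On $[0,e^3]$, Taylor's theorem gives
\[w^{1-b}\le b+(1-b)w-\frac{b(w-1)^2}{400}.\]
Summing over $Y$ and using \eqref{eq:w}, we obtain $1-\xi\le1+2b\gamma-bV/1600$. This is false, because $\xi\le10^{-4}bV$ and $\gamma\le10^{-5}V$.
\end{proof}

\begin{theorem}[Algebraic counting lemma]\label{thm:alg}
Let $\cL=(L_1,\dots,L_m)$ be a binary system of girth at least $g$, with coefficients coprime to $|G|$. Take $\delta$ from Theorem~\ref{thm:kernel} with $\eps=1/2$, and let $\gamma=10^{-5}\delta^2/m$. Suppose that $f$ is algebraically spread at level $n_0$, and that $f*\mu_B(x_0)=1$ for some $B\in\cB_{n_0}$ and $x_0\in G$. Then there are $\cX\in\cB_{n_0+1}$ and $z\in G$ such that
\[\Ex\prod_{i=1}^mf(z+L_i(\bx))\ge\frac12,\]
where the coordinates of $\bx$ are independent and uniform in $\cX$.
\end{theorem}

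\begin{proof}
Let $B^{(0)}=B$ and $B^{(j+1)}=(B^{(j)})^-$, and let $Q$ be the product of the coefficients of $\cL$. Put $\cX=B^{(2)}$ and $E=Q\cdot B^{(4)}$. For each coefficient $\lambda$, the sets $\lambda\cdot\cX$ and $E$ belong to $\cB_{n_0+1}$. As $M$ is large, $\lambda\cdot\cX\subseteq B^-$ and $E\subseteq\lambda\cdot B^{(3)}$. In particular, $|\lambda\cdot\cX+E|\le e^\gamma|\cX|$.

If $L_i$ has coefficients $\lambda$ and $\eta$, put $W_i(x,y)=f(z+\lambda x+\eta y)$ on $\cX\times\cX$. For $S,T\subseteq\cX$ of densities $s,t>0$, Proposition~\ref{prop:rect} with the Bohr set $E$ gives
\[\Ex_{S\times T}W_i=f(z+\lambda\cdot S,\ \eta\cdot T)\le e^{\delta/2+\gamma}(e^\gamma/s)^\kappa(e^\gamma/t)^\delta\le e^\delta s^{-\kappa}t^{-\delta}.\]
The same holds for the transpose of $W_i$.

It remains to choose $z$. Spreadness gives $\Ex W_i\le e^\gamma$ for every $z$. Let $U=x_0+B+B^-+B^-$. For all $x,y\in\cX$, the set $U+\lambda x+\eta y$ contains $x_0+B$. So the average of $\Ex W_i$ over $z\in U$ is at least $|B|/|U|\ge e^{-\gamma}$. Choose $z$ with $\sum_i\Ex W_i\ge me^{-\gamma}$. Then $\Ex W_i\ge1-3m\gamma\ge1-\delta$ for each $i$. All the kernels are therefore spread, and Theorem~\ref{thm:kernel} applies.
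\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\alpha=|A|/|G|>0$ and $L=\log(e/\alpha)$. If $L>M^{1-2/g}$, both bounds hold, so assume otherwise. Take $\delta$ and $\gamma$ as in Theorem~\ref{thm:alg}, and put
\[\alpha_n=\max_{B\in\cB_n}\|1_A*\mu_B\|_\infty\in[\alpha,1].\]
Choose $n_0\ge0$ maximizing $\log\alpha_n-\gamma n$. Then $n_0\le L/\gamma$, and $f=1_A/\alpha_{n_0}$ satisfies the hypotheses of Theorem~\ref{thm:alg}. We obtain $\cX\in\cB_{n_0+1}$ and $z\in G$ such that, with probability at least $\alpha^m/2$, all the $z+L_i(\bx)$ lie in $A$.

For any two forms of $\cL$, some variable occurs in exactly one of them, with a coefficient coprime to $|G|$. So the instance is degenerate with probability at most $m^2/|\cX|$. As $A$ is $\cL$-free, $|\cX|\le2m^2\alpha^{-m}$, that is, $\log|\cX|=O(L)$.

The Bohr set $\cX$ has rank $d=O(LR)=O(K^2L^{g/(g-2)})$ and width at least $e^{-O(KL)}$. The size bound for Bohr sets gives
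\[M\le\log|\cX|+O(dKL)=O\bigl(K^3L^{(2g-2)/(g-2)}\bigr).\]
Since $K=M^{o(1)}$, this proves (i). If $G$ has exponent $q$, then $\cX$ contains the annihilator of its frequencies, a subgroup of index at most $q^d$. Hence $M=O_q(K^2L^{g/(g-2)})$, which proves (ii).\qed

\section{Concluding remarks: the limits of spreadness}\label{sec:conc}

The rate $\kappa$ in Theorem~\ref{thm:kernel} has the best possible exponent. The example is a truncated noise operator on the cube. Related product constructions appear in~\cite{SSTZ,HKL}.

\begin{proposition}\label{prop:sharp}
Let $H$ have girth $g<\infty$. There is $C=C(H)$ such that, for a sequence $L\to\infty$, some symmetric kernel $W$ with values in $[0,e^L]$ has $\Ex W\to1$ and $t_H(W)\ge2$, and yet
\[\Ex_{S\times T}W\le s^{-a}t^{-b}\]
for all sets $S,T$ of densities $s,t>0$ and all $a,b\in(0,1)$ with $ab\ge CL^{-2/(g-2)}$.
\end{proposition}

\begin{proof}
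Let $\cX=\{-1,1\}^n$, $\eta=n^{-1/g}$, and $W_0(x,y)=\prod_i(1+\eta x_iy_i)$. The two-function hypercontractivity theorem~\cite[Section 10.1]{OD} states that $\Ex u(\bx)W_0(\bx,\by)v(\by)\le\|u\|_{1+a}\|v\|_{1+b}$ when $\eta^2\le ab\le1$. So $W_0$ satisfies the rectangle bound whenever $ab\ge\eta^2$.

Summing over the edge sets $F\subseteq E(H)$ in which every degree is even,
\[t_H(W_0)=\Bigl(\sum_F\eta^{|F|}\Bigr)^n\ge(1+\eta^g)^n\to e .\]
Normalize $\nu_H$ to a probability measure. Under it the $n$ coordinates are independent, and $\Ex\bx_{u,i}\bx_{v,i}=O(\eta)$ for each edge $uv$. Thus $\eta\sum_i\bx_{u,i}\bx_{v,i}$, which is at least $\log W_0(\bx_u,\bx_v)$, has mean and variance $O(\eta^2n)$. The same is true when $H$ is replaced by a single edge.

Take $L=C'\eta^2n=C'n^{1-2/g}$ with $C'$ large, and let $W=W_0\cdot1_{\{W_0\le e^L\}}$. By Chebyshev's inequality, $\Ex W\to1$ and $t_H(W)/t_H(W_0)\to1$. Finally, $\eta^2=(L/C')^{-2/(g-2)}$.
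\end{proof}

Two questions are left open. For odd girth $g\ge5$, our theorems apply only with $g-1$, and we do not know whether the exponent $2/(g-2)$ in Proposition~\ref{prop:sharp} is attained for every such graph. More importantly, one would like the exponent $1/2-o(1)$ for every binary system, and Theorem~\ref{thm:main} reaches it only in the limit of large girth. By Proposition~\ref{prop:sharp}, this gap cannot be closed by improving the rate $\kappa$ in Theorem~\ref{thm:kernel}.

\end{document}
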